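\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem*{theorema}{Theorem A}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bH}{\mathbf{H}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title[Sharp stability on Cartan--Hadamard manifolds]{Sharp stability of the log-Sobolev, Sobolev and isoperimetric inequalities on Cartan--Hadamard manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Euclidean logarithmic Sobolev, $L^2$-Sobolev and isoperimetric inequalities are stable, with the optimal exponent $2$, on every Cartan--Hadamard manifold. No lower curvature bound is assumed, and the constants do not depend on the manifold. For the logarithmic Sobolev inequality the constant is also independent of the dimension and of the scale. This extends to nonpositive curvature the theorems of Dolbeault--Esteban--Figalli--Frank--Loss, Bianchi--Egnell and Fusco--Maggi--Pratelli. The proofs show that a near optimizer almost reverses an uncertainty principle of Heisenberg or Hardy type about a suitable centre.
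\end{abstract}
\maketitle

\section{Introduction}

This paper has three aims. The first is a stability estimate for the sharp logarithmic Sobolev inequality on Cartan--Hadamard manifolds, with one constant for all manifolds, dimensions and scales. The second is a Bianchi--Egnell estimate for the Sobolev inequality on these manifolds. The third is the sharp quantitative form of the Cartan--Hadamard isoperimetric inequality.

In what follows $M$ is a Cartan--Hadamard manifold of dimension $N\geq2$: it is smooth, complete, simply connected and of nonpositive sectional curvature. Functions are real valued. We write $dV$ for the Riemannian measure, $|E|$ and $P(E)$ for volume and perimeter, and $\omega$ for the volume of the unit ball of $\R^N$. For $o\in M$ put
\[
\rho_o=d(o,\cdot),\qquad \Phi_o=\exp_o^{-1}:M\to T_oM\cong\R^N,\qquad j_o=|\det d\Phi_o|\in(0,1].
\]
Thus $j_o\,dV$ is Lebesgue measure in normal coordinates. On $\R^N$ we have $j_o=1$, and on the hyperbolic space $\mathbb{H}^N$ we have $j_o=(\rho_o/\sinh\rho_o)^{N-1}$.

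Our starting point is the Heisenberg uncertainty principle $\|\nabla u\|_2\|\rho_ou\|_2\geq\frac N2\|u\|_2^2$, which holds on every such $M$ \cite{Kr}. Its sharp stability on $\R^N$ was obtained in \cite{CFLL} from an exact remainder and the Gaussian Poincar\'e inequality. Do, Ganguly, Lam and Lu \cite{DGLL} carried this method to $\mathbb{H}^N$, and also proved there a logarithmic Sobolev inequality for Gaussian measures; see also \cite{DGLL2}. Their scale-invariant estimates for the distance to the Gaussians contain either a decaying weight or a constant that depends on a bound for the scale. Their work raises the general problem of finding stability estimates in negative curvature that are as uniform as the Euclidean ones.

On $\R^N$ the basic results of this kind are those of Bianchi and Egnell \cite{BE} for the Sobolev inequality, of Fusco, Maggi and Pratelli \cite{FMP} for the isoperimetric inequality, and of Dolbeault, Esteban, Figalli, Frank and Loss \cite{DEFFL} for the logarithmic Sobolev inequality. On a general $M$, the inequalities themselves were settled only recently.

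\begin{theorema}[\cite{OAI,ADNR}]
Every set $E\subset M$ of finite volume satisfies $P(E)\geq N\omega^{1/N}|E|^{(N-1)/N}$.
\end{theorema}

This was the Cartan--Hadamard conjecture. It is due to Weil for $N=2$, Kleiner \cite{Kl} for $N=3$ and Croke \cite{Cr} for $N=4$; further dimensions were treated by Chen, Ghomi and Wang \cite{CGW}. It implies the Sobolev and logarithmic Sobolev inequalities with their Euclidean constants. For the latter, see also \cite{CM}. Equality cases are studied in \cite{OAI,ADNR,CM}. Quantitative results are known on $\mathbb{H}^N$, for the hyperbolic isoperimetric inequality \cite{BDS} and for Poincar\'e--Sobolev inequalities \cite{BGKM,LSW}. To our knowledge, the following question has remained open.

\medskip
\noindent\textbf{Question:} \textit{Do the three Euclidean stability theorems hold on all Cartan--Hadamard manifolds, with constants independent of the manifold?}
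\medskip

The Euclidean proofs use symmetrization or compactness, and neither is available in this class. Moreover, a unit ball of $M$ can have arbitrarily large volume, and $e^{-\rho_o^2}$ need not be integrable. We therefore transplant the Euclidean optimizers by the isometry $f\mapsto\sqrt{j_o}\,f\circ\Phi_o$ from $L^2(\R^N)$ onto $L^2(M)$, and we also estimate the size of $1-j_o$.

Our first result concerns the logarithmic Sobolev inequality. For $\lambda>0$ and $\|u\|_2=1$ let
\begin{gather*}
\delta_\lambda(u)=2\lambda^2\int_M|\nabla u|^2dV-\int_Mu^2\log u^2\,dV-\frac N2\log(2\pi e^2\lambda^2),\\
\Gamma_{o,\lambda}=(2\pi\lambda^2)^{-N/4}e^{-\rho_o^2/(4\lambda^2)},\qquad G_{o,\lambda}=\sqrt{j_o}\,\Gamma_{o,\lambda}.
\end{gather*}
Note that $\|G_{o,\lambda}\|_2=1$.

\begin{theorem}\label{T1}
There is a numerical constant $c>0$ such that, for every Cartan--Hadamard manifold $M$, every $\lambda>0$ and every $u\in W^{1,2}(M)$ with $\|u\|_2=1$,
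\[
\delta_\lambda(u)\geq c\inf_{o\in M,\ \pm}\int_M\Big(|u\pm G_{o,\lambda}|^2+(1-j_o)u^2\Big)dV.
\]
\end{theorem}

On $\mathbb{H}^N$ this controls the unweighted distance to the Gaussians of \cite{DGLL}, with a free centre, at all scales.

\begin{corollary}\label{C1}
There is a numerical constant $c>0$ such that, for $M=\mathbb{H}^N$ and $u,\lambda$ as above,
\[
\delta_\lambda(u)\geq c\inf_{a\in\R,\ o\in\mathbb{H}^N}\big\|u-ae^{-\rho_o^2/(4\lambda^2)}\big\|_2^2+c\min\{1,N^2\lambda^2\}.
\]
\end{corollary}

Our second result concerns the Sobolev inequality. For $N\geq3$ let
\[
S_N=\frac{N(N-2)}4|\Sp^N|^{2/N},\qquad U_{o,\lambda}=\Big(\frac{2\lambda}{\lambda^2+\rho_o^2}\Big)^{(N-2)/2},
\]
and let $\dot W^{1,2}(M)$ be the completion of $C_c^\infty(M)$ under $\|\nabla u\|_2$.

\begin{theorem}\label{T2}
For $N\geq3$ there is $c(N)>0$ such that, for every Cartan--Hadamard $N$-manifold $M$ and every $u\in\dot W^{1,2}(M)$,
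\[
\|\nabla u\|_2^2-S_N\|u\|_{\frac{2N}{N-2}}^2\geq c(N)\inf_{a,o,\lambda}\int_M\Big(\big|\nabla u-a\sqrt{j_o}\,\nabla U_{o,\lambda}\big|^2+(1-j_o)|\nabla u|^2\Big)dV,
\]
where $a\in\R$, $o\in M$ and $\lambda>0$.
\end{theorem}

Our third result is the quantitative form of Theorem A. If $|E|=\omega r^N$ with $0<r<\infty$, define
\[
\mathcal{A}(E)=\frac1{|E|}\inf_{o\in M}\Big(|E\setminus B_r(o)|+\int_{E\cap B_r(o)}(1-j_o)\,dV\Big).
\]
On $\R^N$ this is half the Fraenkel asymmetry $\inf_o|E\triangle B_r(o)|/|E|$.

\begin{theorem}\label{T3}
For $N\geq2$ there is $c(N)>0$ such that, for every Cartan--Hadamard $N$-manifold $M$ and every $E\subset M$ with $0<|E|<\infty$,
\[
P(E)\geq N\omega^{1/N}|E|^{(N-1)/N}\big(1+c(N)\mathcal{A}(E)^2\big).
\]
\end{theorem}

On $\R^N$ these are the stability theorems of \cite{DEFFL,BE,FMP}, so the exponent $2$ is optimal in each. We do not optimize the constants. In particular, we do not obtain in Theorem \ref{T2} the rate $c(N)\sim1/N$ known on $\R^N$ \cite{DEFFL}.

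The inequalities without remainders are reproved along the way, so Theorem A is not assumed; we claim no novelty for them. Their proofs use the centring and second variation argument of Hersch \cite{He} and Frank and Lieb \cite{FL}. A sharp quadratic Sobolev inequality at the critical exponent is also used for Theorem A in \cite{ADNR}.

For the remainders we borrow the following ideas. Our two penalizations are modelled on the selection principle of Cicalese and Leonardi \cite{CL}. Conditioning on a Gaussian observation was used for stability on $\R^N$ in \cite{ELS}, and we apply a theorem of Fathi, Indrei and Ledoux \cite{FIL}. Proposition \ref{KM} is a curved counterpart of an estimate of Krummel and Maggi \cite{KM}.

Section \ref{s2} contains the comparison facts and a Poincar\'e inequality that requires no lower curvature bound. Sections \ref{s3}, \ref{s4} and \ref{s5} prove Theorems \ref{T1}, \ref{T2} and \ref{T3}, in this order.

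\section{Normal coordinates and a Poincar\'e inequality with volume defect}\label{s2}

We drop the subscript $o$ when the centre is fixed, and put $X=\rho\nabla\rho$. By Hessian comparison, the trace of $\nabla X$ on any $n$-plane is at least $n$. By Rauch's theorem, the singular values $s_i$ of $d\Phi$ are at most $1$. Their product is $j$, so
\begin{equation}\label{rauch}
j\leq s_i\leq1,\qquad |d\Phi|^2:=\sum s_i^2\leq N-(1-j).
\end{equation}
A vector field $Y$ on $\R^N$ gives a field $\widetilde Y$ on $M$, and a change of variables yields its divergence:
\begin{equation}\label{piola}
\widetilde Y=j\,(d\Phi)^{-1}(Y\circ\Phi),\qquad \dv\widetilde Y=j\,(\dv Y)\circ\Phi.
\end{equation}

The barycentre of a compactly supported probability measure $\nu$ is the unique minimizer of the uniformly convex function $o\mapsto\int\rho_o^2d\nu$. It satisfies $\int\Phi_o\,d\nu=0$. Multiplying the metric by a constant preserves the class of Cartan--Hadamard manifolds. We call this \emph{rescaling}; it takes the place of dilations.

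For $a\in\R$ put $T_a(s)=\min\{|s|,|s-a|\}$.

\begin{lemma}\label{defect}
Let $\sigma$ be the standard Gaussian measure $\gamma$ on $\R^N$ or the uniform probability measure on $\Sp^N$. Let $j$ be any measurable function with values in $(0,1]$, and let $f\in W^{1,2}(\sigma)$ have median $a$. Then
\[
\int(f-a)^2d\sigma\leq72\int j|\nabla f|^2d\sigma+\int(j^{-1}-1)f^2d\sigma.
\]
\end{lemma}

\begin{proof}
Call the three integrals $I_0,I_1,I_2$. The Gaussian and spherical isoperimetric inequalities give Cheeger's inequality $\int|\psi|\,d\sigma\leq\sqrt2\int|\nabla\psi|\,d\sigma$ for $\psi$ with median zero. The increasing function $\Psi(s)=\int_a^sT_a$ satisfies $|\Psi(s)|\geq(s-a)^2/6$. Indeed, if $a\geq0$, then $|\Psi(s)|$ equals $(s-a)^2/2$, $a^2/4-s^2/2$ or $a^2/4+s^2/2$ according as $s\geq a/2$, $0\leq s\leq a/2$ or $s\leq0$. Also
\[
j^{-1}T_a(f)^2\leq(f-a)^2+(j^{-1}-1)f^2.
\]
Taking $\psi=\Psi(f)$, we get
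\[
I_0\leq6\sqrt2\int T_a(f)|\nabla f|\,d\sigma\leq6\sqrt{2I_1(I_0+I_2)}\leq36I_1+\tfrac12(I_0+I_2).\qedhere
\]
\end{proof}

We shall twice use the inequality
\begin{equation}\label{elem}
(1+x)^p\geq1+px-(1-p)x^2\qquad(x\geq-1,\ 0<p<1),
\end{equation}
which follows from $(1+x)^{p-1}\geq1-(1-p)x$.

\section{Stability of the log-Sobolev inequality---Proofs of Theorem \ref{T1} and Corollary \ref{C1}}\label{s3}

Fix a geodesic ball $\Omega$, and let $\cS$ be the set of nonnegative $v\in W_0^{1,2}(\Omega)$ with $\|v\|_2=1$. For $v\in\cS$ put $\nu_v=v^2dV$, $\lambda(v)^2=N/(4\|\nabla v\|_2^2)$ and $\delta(v)=\delta_{\lambda(v)}(v)$. Then
\begin{equation}\label{scale}
\delta_\lambda(v)=\delta(v)+\frac N2(x-1-\log x),\qquad x=\lambda^2/\lambda(v)^2.
\end{equation}
With $o$ the barycentre of $\nu_v$, define
\[
D(v)=\int\Big(\frac{\rho_o^2}{\lambda(v)^2}-|d\Phi_o|^2\Big)d\nu_v.
\]
Both $\delta$ and $D$ are unchanged when we rescale the metric and renormalize $v$.

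\subsection{From the uncertainty principle to the log-Sobolev inequality}

\begin{lemma}\label{HUP}
For $v\in\cS$ we have $D(v)>0$ and, with $o$ the barycentre,
\[
\int(1-j_o)v^2dV\leq D(v),\qquad\|v-G_{o,\lambda(v)}\|_2^2\leq72D(v).
\]
\end{lemma}

\begin{proof}
Rescale so that $\lambda(v)=1$, and write $\Gamma=\Gamma_{o,1}$, $G=G_{o,1}$, $f=v/\Gamma$. As in \cite{CFLL,DGLL}, integration by parts gives
\[
4\int\Gamma^2|\nabla f|^2dV=\int|2\nabla v+vX|^2dV=N+\int(\rho^2-2\dv X)\,d\nu_v\leq\int\rho^2d\nu_v-N.
\]
By \eqref{rauch},
\[
4\int\Gamma^2|\nabla f|^2dV+\int(1-j)v^2dV\leq D(v).
\]
Since $f$ has compact support, it is not constant, and $D(v)>0$.

In normal coordinates $\Gamma^2dV=j^{-1}d\gamma$, and the Riemannian norm of $df$ is at least $j$ times its Euclidean norm. So the integrals of Lemma \ref{defect} satisfy $4I_1+I_2\leq D(v)$, and
\[
\|v-aG\|_2^2=\int(fj^{-1/2}-a)^2d\gamma\leq2I_0+2I_2\leq36D(v).
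\]
As $v$ and $G$ are nonnegative unit vectors, $\|v-G\|_2^2\leq2(1-\langle v,G\rangle^2)\leq2\|v-aG\|_2^2$.
\end{proof}

Let $\phi$ be Lipschitz on $\overline\Omega$ with $\int\phi\,d\nu_v=0$. For small $t$ put $v_\pm=v\sqrt{1\pm t\phi}\in\cS$. The cross terms cancel in the following average:
\begin{align}
\frac{\delta_\lambda(v_+)+\delta_\lambda(v_-)}2-\delta_\lambda(v)
&=\int\Big(\frac{\lambda^2t^2|\nabla\phi|^2}{2(1-t^2\phi^2)}-\frac12\sum_\pm(1\pm t\phi)\log(1\pm t\phi)\Big)d\nu_v\nonumber\\
&=\frac{t^2}2\int(\lambda^2|\nabla\phi|^2-\phi^2)\,d\nu_v+O(t^4).\label{pm}
\end{align}
The error depends only on bounds for $|\phi|$ and $\lambda|\nabla\phi|$.

\begin{proposition}\label{LSI}
We have $\delta\geq0$ on $\cS$.
\end{proposition}

\begin{proof}
Let $\varepsilon>0$. By the Euclidean logarithmic Sobolev inequality, $\overline\Omega$ has a finite cover by charts in each of which $\delta\geq-\varepsilon$. Take a subordinate partition of unity $\sum\chi_i^2=1$. We have $\sum|\nabla(\chi_iv)|^2=|\nabla v|^2+v^2\sum|\nabla\chi_i|^2$, and $-\int p\log p$ is concave in the density $p$. Hence $\delta_\lambda(v)\geq-\varepsilon-C\lambda^2$ for all $v\in\cS$ and $\lambda>0$, with $C=C(\Omega,\varepsilon)$.

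Suppose that $\inf_\cS\delta<0$. Then $\lambda(v)$ stays away from zero along a minimizing sequence, so the sequence is bounded in $W_0^{1,2}(\Omega)$. By Rellich's theorem there is a minimizer $v$. Now \eqref{pm} gives $\int\phi^2d\nu_v\leq\lambda(v)^2\int|\nabla\phi|^2d\nu_v$. Summing over the coordinates of $\Phi_o$, with $o$ the barycentre, we get $D(v)\leq0$. This contradicts Lemma \ref{HUP}.
\end{proof}

Together with \eqref{scale}, this shows that
\begin{equation}\label{half}
\delta_1(v)\leq1/4\quad\Longrightarrow\quad\lambda(v)^2\geq1/2.
\end{equation}

\subsection{Selection of a measure with a Poincar\'e inequality}
We say that $\nu$ satisfies $\mathrm{PI}(L)$ if $\Var_\nu\phi\leq L\int|\nabla\phi|^2d\nu$ for all Lipschitz $\phi$. We call $v\in\cS$ \emph{$L$-regular} if $\nu_v$ satisfies $\mathrm{PI}(L\lambda(v)^2)$. This property is invariant under rescaling. Relative entropy is denoted by $\cH(\nu|\mu)=\int\log(d\nu/d\mu)\,d\nu$.

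\begin{lemma}\label{select}
Let $u\in\cS$ and $\delta_1(u)\leq1/4$. There is a $4$-regular $v\in\cS$ such that $\nu_v$ satisfies $\mathrm{PI}(2)$, $\delta_1(v)\leq\delta_1(u)$ and $\|v-u\|_2^2\leq2\delta_1(u)$.
\end{lemma}

\begin{proof}
Minimize $\delta_1(v)+\frac12\cH(\nu_v|\nu_u)$ over $\cS$. By \eqref{scale} and Proposition \ref{LSI}, sublevel sets are bounded in $W_0^{1,2}(\Omega)$. Relative entropy is lower semicontinuous, so a minimizer $v$ exists. Comparison with $u$ gives both estimates, since $\|v-u\|_2^2\leq\cH(\nu_v|\nu_u)$. The average of $\cH(\nu_{v_\pm}|\nu_u)$ is
\[
\cH(\nu_v|\nu_u)+\frac{t^2}2\int\phi^2d\nu_v+O(t^4).
\]
Hence minimality and \eqref{pm} give $\mathrm{PI}(2)$. By \eqref{half}, $v$ is $4$-regular.
\end{proof}

\subsection{The local estimate}
For $0<\tau<1$ and $z\in\R^N$, let $k_\tau(z,\cdot)$ be the Gaussian density with mean $\sqrt\tau z$ and covariance $(1-\tau)\mathrm{Id}$. We identify absolutely continuous measures on $\R^N$ with their densities.

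\begin{lemma}\label{OU}
Let $L\geq1$. Let $p$ be a compactly supported probability density on $\R^N$ with mean zero that satisfies $\mathrm{PI}(L)$, and suppose that $h:=\|\sqrt p-\sqrt\gamma\|_2\leq1/2$. Then $p_\tau=\int k_\tau(z,\cdot)p(z)\,dz$ satisfies
\[
\cH(p_\tau|\gamma)\leq128L(2\tau)^{1+\vartheta}h^2\qquad(0<\tau\leq1/2),
\]
where $\vartheta>0$ depends only on $L$.
\end{lemma}

\begin{proof}
Let $W_2$ be the quadratic Wasserstein distance. We first recall a transport inequality; compare \cite{Di}. If a density $\mu$ satisfies $\mathrm{PI}(L)$ and $(1+r)\mu$ is a probability density, then
\begin{equation}\label{TV}
W_2^2((1+r)\mu,\mu)\leq4L\|r\|_{L^2(\mu)}^2.
\end{equation}
To see this, let $\psi_s$ be the Hopf--Lax solution of $\partial_s\psi_s+\frac12|\nabla\psi_s|^2=0$ with bounded Lipschitz data, and let $\ell(s)=1-(1-s)^2$. With norms in $L^2(\mu)$,
\[
\frac d{ds}\int\psi_s(1+\ell r)\,d\mu\leq-\frac{1-\ell}2\|\nabla\psi_s\|^2+\ell'\sqrt L\,\|r\|\,\|\nabla\psi_s\|\leq2L\|r\|^2.
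\]
Integration over $[0,1]$ and Kantorovich duality give \eqref{TV}.

Let $Z=\int\min\{p,\gamma\}\geq1-h\geq1/2$. The density of $\min\{p,\gamma\}/Z$ relative to $p$ has variance at most $Z^{-2}\int(p-\gamma)_+^2/p\leq16h^2$. The same bound holds relative to $\gamma$. By \eqref{TV} and the triangle inequality, $W_2(p,\gamma)\leq16\sqrt L\,h$. The kernel $k_\tau$ preserves $\gamma$, so joint convexity of relative entropy gives
\[
\cH(p_{1/2}|\gamma)\leq\tfrac12W_2^2(p,\gamma)\leq128Lh^2.
\]

We now use \cite[Theorem 1]{FIL}: there is $\vartheta=\vartheta(L)>0$ such that, in every dimension, every centred density $\mu$ satisfying $\mathrm{PI}(L)$ obeys
\[
\mathcal{I}(\mu|\gamma):=\int|\nabla\log(\mu/\gamma)|^2d\mu\geq2(1+\vartheta)\cH(\mu|\gamma).
\]
Each $p_\tau$ is centred. By tensorization it satisfies $\mathrm{PI}(\tau L+1-\tau)$, hence $\mathrm{PI}(L)$. De Bruijn's identity therefore gives
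\[
\tau\frac d{d\tau}\cH(p_\tau|\gamma)=\frac12\mathcal{I}(p_\tau|\gamma)\geq(1+\vartheta)\cH(p_\tau|\gamma).
\]
Integrating from $\tau$ to $1/2$ finishes the proof.
\end{proof}

Put $d_0=1/288$.

\begin{lemma}\label{local}
Let $L\geq1$. If $v\in\cS$ is $L$-regular and $D(v)\leq d_0$, then $D(v)\leq C_L\delta(v)$, where $C_L$ depends only on $L$.
\end{lemma}

\begin{proof}
Rescale so that $\lambda(v)=1$, and take normal coordinates at the barycentre. The image $p$ of $\nu_v$ under the $1$-Lipschitz map $\Phi$ is centred and satisfies $\mathrm{PI}(L)$. By Lemma \ref{HUP}, $h^2=\|v-G_{o,1}\|_2^2\leq72D(v)\leq1/4$. For $y\in\R^N$ define
\[
v_y=v\,\big(k_\tau(\Phi,y)/p_\tau(y)\big)^{1/2}\in\cS.
\]
We have $\int\nabla_zk_\tau\,dy=0$ and $\int k_\tau^{-1}\nabla_zk_\tau\otimes\nabla_zk_\tau\,dy=\frac\tau{1-\tau}\mathrm{Id}$. Direct computation gives
\begin{align*}
\int4\|\nabla v_y\|_2^2\,p_\tau\,dy&=N+\frac\tau{1-\tau}\int|d\Phi|^2d\nu_v,\\
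\iint v_y^2\log v_y^2\,dV\,p_\tau\,dy&=\int v^2\log v^2dV-\frac N2\log(2\pi e(1-\tau))-\int p_\tau\log p_\tau\,dy,\\
\int p_\tau\log p_\tau\,dy&=\cH(p_\tau|\gamma)-\frac N2\log2\pi-\frac\tau2\int\rho^2d\nu_v-\frac{(1-\tau)N}2.
\end{align*}
Combining these identities with Proposition \ref{LSI}, we obtain
\[
0\leq\int\delta_{\sqrt{1-\tau}}(v_y)\,p_\tau\,dy=\delta(v)-\frac\tau2D(v)+\cH(p_\tau|\gamma).
\]
By Lemma \ref{OU}, the last term is at most $\tau D(v)/4$ for a small $\tau$ depending only on $L$. Take $C_L=4/\tau$.
\end{proof}

\subsection{The global estimate}
Fix a numerical $\varepsilon_0>0$ with $19\varepsilon_0\leq1/4$ and $19C_{40}\varepsilon_0<d_0$.

\begin{lemma}\label{global}
If $v\in\cS$ is $4$-regular and $\delta(v)\leq\varepsilon_0$, then $D(v)<d_0$.
\end{lemma}

\begin{proof}
Let $v$ be a counterexample. We construct a counterexample $\tilde v$ with $\delta(\tilde v)\leq\delta(v)-\eta$, where $\eta>0$ depends only on $N$. Iteration then contradicts Proposition \ref{LSI}. Rescale so that $\lambda(v)=1$, and take normal coordinates at the barycentre.

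\textbf{Step 1: lowering the deficit.} Some coordinate $\Phi_i$ satisfies $\int(\Phi_i^2-|\nabla\Phi_i|^2)\,d\nu_v\geq d_0/N$. Applying $\mathrm{PI}(4)$ to $\Phi_i$ and to $\Phi_i^2$ gives $\int\Phi_i^2d\nu_v\leq4$ and $\int\Phi_i^4d\nu_v\leq80$. We may therefore truncate $\Phi_i$ at a level depending only on $N$, and subtract the mean, to get a $1$-Lipschitz $\phi$ with
\[
\int\phi\,d\nu_v=0,\qquad|\phi|\leq C(N),\qquad\int(\phi^2-|\nabla\phi|^2)\,d\nu_v\geq\frac{d_0}{2N}.
\]
By \eqref{pm} with a small $t=t(N)$, one of $v_\pm$ has $\delta_1(v_\pm)\leq\delta(v)-\eta$ and $\|v_\pm-v\|_2^2\leq\varepsilon_0$. Apply Lemma \ref{select} to it. We get a $4$-regular $\tilde v$ such that $\nu_{\tilde v}$ satisfies $\mathrm{PI}(2)$ and
\[
\delta(\tilde v)\leq\delta_1(\tilde v)\leq\delta(v)-\eta,\qquad\|\tilde v-v\|_2\leq3\sqrt{\varepsilon_0}.
\]

\textbf{Step 2: $D(\tilde v)\geq d_0$.} For $0\leq s\leq1$ let $\mu_s=(1-s)v^2+s\tilde v^2$ and $v_s=\sqrt{\mu_s}\in\cS$. The function $s\mapsto\|\nabla v_s\|_2^2$ is finite, convex and lower semicontinuous, hence continuous on $[0,1]$. The barycentre is continuous in $s$ by uniform convexity. Thus $D(v_s)$ is continuous.

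The entropy $-\int\mu_s\log\mu_s$ exceeds the linear interpolation of its end values by $(1-s)\cH(\mu_0|\mu_s)+s\cH(\mu_1|\mu_s)$. Since $\log x\leq x-1$, this is at most
\[
s(1-s)\int\frac{(\mu_0-\mu_1)^2}{\mu_s}\leq\int\frac{(\mu_0-\mu_1)^2}{\mu_0+\mu_1}\leq2\|v-\tilde v\|_2^2\leq18\varepsilon_0.
\]
So $\delta_1(v_s)\leq19\varepsilon_0$, and $\lambda(v_s)^2\geq1/2$ by \eqref{half}.

Let a Lipschitz function have means $a_0,a_1$ and variances $V_0,V_1$ under $\mu_0,\mu_1$. As $\int\min\{\mu_0,\mu_1\}\geq1-3\sqrt{\varepsilon_0}\geq1/2$, we have $(a_0-a_1)^2\leq4(V_0+V_1)$. Its variance under $\mu_s$ is therefore
\[
(1-s)V_0+sV_1+s(1-s)(a_0-a_1)^2\leq5\big((1-s)V_0+sV_1\big).
\]
Hence $\mu_s$ satisfies $\mathrm{PI}(20)$, and $v_s$ is $40$-regular. If $D(v_s)=d_0$ for some $s$, Lemma \ref{local} gives $d_0\leq19C_{40}\varepsilon_0$, which is false. Since $D(v_0)\geq d_0$, we conclude that $D(\tilde v)\geq d_0$.
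\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Rescale so that $\lambda=1$. The positive part of $u^2\log u^2$ is integrable by the Sobolev embedding on $M$ \cite{HS}. If the negative part is not, then $\delta_1(u)=\infty$. Otherwise, cutting off and using dominated convergence, we may assume that $u\in W_0^{1,2}(\Omega)$ for a ball $\Omega$. The infimum in the theorem is at most $3$, so we may also assume that $\varepsilon:=\delta_1(u)\leq\varepsilon_0$.

Apply Lemma \ref{select} to $|u|$, and let $o$ be the barycentre for the resulting $v$. Lemmas \ref{global}, \ref{local} and \ref{HUP} give
\[
\|v-|u|\|_2^2\leq2\varepsilon,\qquad\|v-G_{o,\lambda(v)}\|_2^2+\int(1-j_o)v^2dV\leq73C_4\varepsilon.
\]
With $x=\lambda(v)^{-2}$, a Gaussian integral and \eqref{scale} give
\[
\|G_{o,1}-G_{o,\lambda(v)}\|_2^2=2-2\Big(\frac{2\sqrt x}{1+x}\Big)^{N/2}\leq N\log\frac{1+x}{2\sqrt x}\leq\frac N2(x-1-\log x)\leq\varepsilon.
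\]
Finally, let $m_\pm$ be the squared norms of the positive and negative parts of $u$. Applying Proposition \ref{LSI} to each normalized part, we get
\[
\varepsilon\geq-\sum m_\pm\log m_\pm\geq(\log2)\min m_\pm.
\]
So $u$ or $-u$ is within $\sqrt{6\varepsilon}$ of $|u|$ in $L^2$. The triangle inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
On $\mathbb{H}^N$ we have $1+(N-1)\rho^2/6\leq j^{-1}\leq e^{(N-1)\rho^2/6}$. The integral $\int(1-j_o)G_{o,\lambda}^2dV$ does not depend on $o$, and it is at most $C\delta_\lambda(u)$ by Theorem \ref{T1}. It is at least $c\min\{1,N^2\lambda^2\}$, because $\gamma(|z|^2\geq N/2)\geq1/8$ by the Paley--Zygmund inequality. If $N\lambda\geq1$, take $a=0$. Otherwise
\[
\|\Gamma_{o,\lambda}-G_{o,\lambda}\|_2^2\leq\|\Gamma_{o,\lambda}\|_2^2-1\leq\big(1-(N-1)\lambda^2/3\big)^{-N/2}-1\leq CN^2\lambda^2,
\]
and the claim follows from Theorem \ref{T1}.
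\end{proof}

\section{Stability of the Sobolev inequality---Proof of Theorem \ref{T2}}\label{s4}

From now on, $c$ and $C$ denote positive constants depending only on $N$.

\subsection{A Hardy identity and the sharp inequality on submanifolds}
For use in Section \ref{s5}, we begin in a wider setting. Let $\Sigma\subset M$ be a $C^1$ submanifold without boundary, of dimension $n\geq3$, not necessarily complete. Assume that it has a bounded normal mean curvature vector $\bH$ in the weak sense:
\[
\int_\Sigma\dv_\Sigma Y=-\int_\Sigma\langle\bH,Y\rangle
\]
for $C^1$ fields $Y$ with compact support in $\Sigma$. The case $\Sigma=M$, $\bH=0$ is included. With gradients taken on $\Sigma$, put
\[
q=\frac{2n}{n-2},\qquad b_n=\frac{n(n-2)}4,\qquad Q(u)=\int_\Sigma\big(|\nabla u|^2+b_n|\bH/n|^2u^2\big).
\]
Given a centre $o$, define
\[
w=\frac2{1+\rho^2},\qquad U=w^{(n-2)/2},\qquad\Theta=\frac{(2\Phi,\,1-\rho^2)}{1+\rho^2}:M\to\Sp^N.
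\]
The singular values of $d\Theta$ are $ws_i$.

For compactly supported $u\in W^{1,2}(\Sigma)$ we claim that
\begin{equation}\label{hardy}
Q(u)=\int_\Sigma U^2|\nabla(u/U)|^2+\int_\Sigma(b_nw^2+\mathcal{E})u^2,
\end{equation}
where
\[
\mathcal{E}=\frac{n-2}2\,w\,(\dv_\Sigma X-n)+b_n|wX^\perp+\bH/n|^2\geq0.
\]
By density we may take $u$ of class $C^1$. The choice $Y=u^2wX$ gives
\[
-\int_\Sigma2uw\langle\nabla u,X^\top\rangle=\int_\Sigma u^2\big(w\dv_\Sigma X-w^2|X^\top|^2+w\langle\bH,X\rangle\big).
\]
Insert this in the integral of $U^2|\nabla(u/U)|^2=|\nabla u+\frac{n-2}2wuX^\top|^2$, and use $2w-w^2|X^\top|^2=w^2(1+|X^\perp|^2)$. This proves \eqref{hardy}.

\begin{lemma}\label{centre}
Let $\nu$ be a compactly supported probability measure on $M$ without atoms. After a rescaling, there is a centre $o$ with $\int\Theta\,d\nu=0$.
\end{lemma}

\begin{proof}
Consider $\int\log(\lambda+\rho_o^2/\lambda)\,d\nu$ on $M\times(0,\infty)$. The integrand is at least $\log\max\{\lambda,2\rho_o\}$, so the integral tends to infinity as $o\to\infty$ or $\lambda\to\infty$. Choose $r$ such that every ball of radius $r$ has mass at most $1/3$. For $\lambda<r$ the integral is at least $\frac13\log\lambda+\frac23\log(r^2/\lambda)$, which tends to infinity as $\lambda\to0$. So there is a minimum point. After rescaling to $\lambda=1$, the critical point equations read $\int\Theta\,d\nu=0$.
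\end{proof}

\begin{proposition}\label{Sob}
Every compactly supported $u\in W^{1,2}(\Sigma)$ satisfies $Q(u)\geq S_n\|u\|_q^2$.
\end{proposition}

\begin{proof}
Points have zero capacity, so we may puncture the compact components of $\Sigma$ and assume that there are none. Let $\Omega$ be a relatively compact open subset of $\Sigma$, and suppose that the best constant $S$ on $W_0^{1,2}(\Omega)$ is less than $S_n$.

As in Aubin's argument, $S$ is then attained. Indeed, a partition of unity gives $(S_n-\varepsilon)\|r\|_q^2\leq\|\nabla r\|_2^2+C_{\Omega,\varepsilon}\|r\|_2^2$ on $W_0^{1,2}(\Omega)$. Let $u$ be the weak limit of a normalized minimizing sequence, and put $\ell=1-\|u\|_q^q$. The Brezis--Lieb lemma gives $S\geq S(1-\ell)^{2/q}+S_n\ell^{2/q}$, so $\ell=0$.

Apply Lemma \ref{centre} to the measure with density $|u|^q$ on $\Sigma$. If $\int\phi|u|^q=0$, averaging the inequality $Q\geq S\|\cdot\|_q^2$ over $u\sqrt{1\pm t\phi}$ and letting $t\to0$ gives
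\[
\int|\nabla\phi|^2u^2\geq(q-2)Q(u)\int\phi^2|u|^q.
\]
Sum over the coordinates of $\Theta$. Since $|\Theta|=1$ and $\sum|\nabla\Theta_i|^2\leq nw^2$ on $\Sigma$, we get $b_n\int w^2u^2\geq Q(u)$. By \eqref{hardy}, $u/U$ is locally constant on $\Sigma$. It has compact support, so $u=0$, a contradiction.
\end{proof}

\subsection{The remainder}

\begin{proof}[Proof of Theorem \ref{T2}]
Take $\Sigma=M$. By density and homogeneity, let $u\in C_c^\infty(M)$ and $\|u\|_q=1$. Apply Lemma \ref{centre} to $|u|^qdV$. Through $\Theta$, regard $j$ and $f=u/U$ as functions on $\Sp^N$; the function $f$ vanishes near the omitted pole. Let $\sigma$ be the uniform probability measure on $\Sp^N$, and let $a$ be a median of $f$. Since $w^NdV=|\Sp^N|j^{-1}d\sigma$, the image of $|u|^qdV$ is $p\,d\sigma$ with $p=|\Sp^N||f|^q/j$. This measure has mean zero. By \eqref{hardy},
\begin{equation}\label{D}
D:=\|\nabla u\|_2^2-b_N\int jw^2u^2dV=\int\Big(U^2|\nabla f|^2+\big(\mathcal{E}+b_N(1-j)w^2\big)u^2\Big)dV.
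\end{equation}

\textbf{Step 1: $D$ controls the remainder.} The norm of $df$ on $M$ is at least $wj$ times its norm on $\Sp^N$. So \eqref{D} and Lemma \ref{defect} give
\begin{equation}\label{fa}
\int(f-a)^2d\sigma+\int(j^{-1}-1)f^2d\sigma\leq CD.
\end{equation}
By \eqref{piola}, $\dv(j\nabla U)=-b_Njw^2U$. Also $\int j|\nabla U|^2dV=b_N|\Sp^N|$, as on $\R^N$. Integration by parts now gives, for every $s\in\R$,
\[
\int j|\nabla u-s\nabla U|^2dV=\int jU^2|\nabla f|^2dV+b_N|\Sp^N|\int(f-s)^2d\sigma.
\]
Taking $s=0$ we find $\int(1-j)|\nabla u|^2dV\leq D$. Taking $s=a$ we find $\int j|\nabla u-a\nabla U|^2dV\leq CD$. Since $(1-\sqrt j)^2\leq1-j$, the integral in Theorem \ref{T2} is at most $CD$.

\textbf{Step 2: $\|p-1\|_{L^1(\sigma)}^2\leq CD$.} We may assume that $D\leq1$. We have $|a|\leq C$, because $\frac12|a|^q\leq\int|f|^qd\sigma\leq|\Sp^N|^{-1}$. The compactly supported function $z=UT_a(f)$ satisfies $|z|\leq|u|$. By \eqref{hardy}, \eqref{D} and \eqref{fa},
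\[
\|\nabla z\|_2^2\leq D+b_N\int jw^2z^2dV\leq CD.
\]
Proposition \ref{Sob} gives $\int j^{-1}T_a(f)^qd\sigma\leq CD^{q/2}$. Considering separately $|f|\leq2|a|$ and $|f|>2|a|$, we see that
\[
\big|j^{-1}|f|^q-|a|^q\big|\leq C\big((j^{-1}-1)f^2+|f-a|+j^{-1}T_a(f)^q\big).
\]
Thus $p$ is within $C\sqrt D$ of a constant in $L^1(\sigma)$. As $\int p\,d\sigma=1$, the claim follows.

\textbf{Step 3: the deficit controls $D$.} For $0<t\leq1/2$ and $\xi,\theta\in\Sp^N$ let
\[
\eta_\xi(\theta)=\Big(\frac{\sqrt{1-t^2}}{1-t\,\xi\cdot\theta}\Big)^{(N-2)/2},\qquad\alpha=\int\eta_\xi^2d\sigma.
\]
These are the conformal images of the constant $1$. Hence $\int\eta_\xi^qd\sigma=1$ and $\int|\nabla\eta_\xi|^2d\sigma=b_N(1-\alpha)$. In particular $1-\alpha\geq ct^2$. By rotation invariance, at every $\theta$,
\[
\int\eta_\xi^2\,d\sigma(\xi)=\alpha,\qquad\int\nabla\eta_\xi\otimes\nabla\eta_\xi\,d\sigma(\xi)=\frac{b_N(1-\alpha)}N\mathrm{Id}.
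\]
Put $u_\xi=u\,(\eta_\xi\circ\Theta)$. Using \eqref{rauch} and $b_N\int w^2u^2dV\leq\|\nabla u\|_2^2$, we obtain
\begin{align*}
\int\|\nabla u_\xi\|_2^2\,d\sigma(\xi)&=\alpha\|\nabla u\|_2^2+\frac{b_N(1-\alpha)}N\int|d\Phi|^2w^2u^2dV\\
&\leq\|\nabla u\|_2^2-\frac{1-\alpha}ND.
\end{align*}

The function $K(\xi)=\|u_\xi\|_q^q=\int\eta_\xi^qp\,d\sigma$ has mean $1$. We have $\eta_\xi^q=1+Nt\,\xi\cdot\theta+O(t^2)$, and $p-1$ is orthogonal to affine functions. So Step 2 gives $|K-1|\leq Ct^2\sqrt D$. By \eqref{elem}, $\int K^{2/q}d\sigma\geq1-Ct^4D$. Applying Proposition \ref{Sob} to each $u_\xi$, we conclude that
\[
\|\nabla u\|_2^2-S_N\geq(ct^2-Ct^4)D.
\]
A small $t=t(N)$ and Step 1 finish the proof.
\end{proof}

\section{The quantitative isoperimetric inequality---Proof of Theorem \ref{T3}}\label{s5}

Put $m=N-1$, and let $\mathbb{B}_r$ be the ball of radius $r$ about $0$ in $\R^N$. A bounded set $F$ of finite perimeter is an \emph{almost minimizer} if, for some $\Lambda$,
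\[
P(F)\leq P(F')+\Lambda|F\triangle F'|
\]
for all bounded $F'$ with $|F\triangle F'|\leq1$.

We use the standard regularity theory for such sets, and only qualitatively; see \cite[Part III]{Ma}, and \cite{Mo} for the passage to Riemannian metrics. After a change on a null set, $F$ is open. Its reduced boundary $\Sigma$ is a $C^1$ hypersurface, open and dense in $\partial F$, with $|\Sigma\cap B_r(y)|\leq C_Fr^m$. The set $\partial F\setminus\Sigma$ is empty for $N\leq7$ and has Hausdorff dimension at most $N-8$ otherwise.

Let $\bn$ be the outer normal. We say that $F$ has mean curvature $H$ if
\begin{equation}\label{fv}
\int_\Sigma\dv_\Sigma Y=\int_\Sigma H\langle Y,\bn\rangle\qquad\text{for all smooth fields }Y.
\end{equation}

\subsection{A linear estimate under a bound on the mean curvature}

\begin{proposition}\label{KM}
Let $F$ be an almost minimizer with $|F|>0$ and $|H|\leq m$. Then $\kappa:=P(F)-|\Sp^m|\geq0$. If also $|F|\geq\omega/2$, there is $o\in M$ with
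\[
|\mathbb{B}_1\setminus\Phi_o(F)|\leq C\kappa.
\]
\end{proposition}

\begin{proof}
Write $A=P(F)$. Integrals are over $\Sigma$ unless indicated otherwise.

\textbf{Step 1: area and diameter.} Let $m\geq3$. Covering $\partial F\setminus\Sigma$ by balls with $\sum r_i^{m-2}$ small, we get cutoffs with compact support in $\Sigma$ that tend to $1$ in $W^{1,2}(\Sigma)$. So Proposition \ref{Sob} gives, for every Lipschitz $u$ on $\partial F$ and with $q=2m/(m-2)$,
\begin{equation}\label{bdry}
\int\big(b_m^{-1}|\nabla u|^2+u^2\big)\geq|\Sp^m|^{2/m}\|u\|_q^2.
\end{equation}
The choice $u=1$ gives $\kappa\geq0$.

For $m=2$ we use the monotonicity identity of Simon \cite{Si}. Take a centre $y\in\Sigma$, insert $Y=X/\max\{\rho,r\}^2$ in \eqref{fv}, and let $r\to0$. The ball $B_r(y)$ contributes $2\pi$ in the limit, and we get
\begin{equation}\label{simon}
\int\Big[\frac{\dv_\Sigma X-2}{\rho^2}+2\Big(\frac{\langle X,\bn\rangle}{\rho^2}-\frac H4\Big)^2+\frac{4-H^2}8\Big]=\frac\kappa2.
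\end{equation}
All three terms are nonnegative. For $m=1$, the components of $\Sigma$ are $C^{1,1}$ Jordan curves, and $\kappa\geq0$ by the Gauss--Bonnet formula.

For the second assertion we may assume that $\kappa$ is small in terms of $N$. The area bound just proved applies to each nonempty open and closed part of $\partial F$, so $\partial F$ is connected. Since $\dv_\Sigma X\geq m$, testing \eqref{fv} with radial fields shows that $e^{mr}r^{-m}|\Sigma\cap B_r(y)|$ is nondecreasing. Hence
\begin{equation}\label{dens}
|\Sigma\cap B_r(y)|\geq ce^{-mr}r^m\qquad(y\in\partial F,\ r>0).
\end{equation}
It follows that $\operatorname{diam}\partial F\leq C$.

\textbf{Step 2: $\partial F$ lies in a thin annulus.} Let $o$ be the barycentre of $\Sigma$, so that $\rho_o\leq C$ on $\Sigma$. We claim that
\begin{equation}\label{var}
\int\rho_o^2\leq A+C\kappa^{1/3}.
\end{equation}
For $m\geq3$, insert $u=1+t\Phi_i$ in \eqref{bdry} and expand. As $b_m(q-2)=m$, we get $m\int\Phi_i^2\leq\int|\nabla\Phi_i|^2+C(\kappa t^{-2}+t)$ for small $t>0$. Sum over $i$ and optimize in $t$.

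For $m=2$ and a centre $y\in\Sigma$, the identity $\int\dv_\Sigma X=\int H\langle X,\bn\rangle$ and \eqref{simon} give
\[
2A=\int\tfrac14H^2\rho_y^2+O(\sqrt\kappa)=\int\rho_y^2+O(\sqrt\kappa).
\]
Now use $\iint d(x,y)^2\geq\iint|\Phi_o(x)-\Phi_o(y)|^2=2A\int\rho_o^2$. For $m=1$, Wirtinger's inequality gives $\int|\Phi_o|^2\leq(A/2\pi)^2A$. This proves \eqref{var}.

From now on the centre is $o$. Put $\varphi=\rho-1$ and $\varepsilon=\max_{\partial F}|\varphi|$. By \eqref{fv} with $Y=X$, we have $\int\rho\geq A$. So \eqref{var} gives $\int\varphi^2\leq C\kappa^{1/3}$, and \eqref{dens} gives $\varepsilon^{m+2}\leq C\kappa^{1/3}$.

The ball $B_{1-\varepsilon}(o)$ is contained in $F$ or disjoint from it. In the second case the field $(\rho-1+\varepsilon)\nabla\rho$ has divergence at least $1$ on $F$, whence $|F|\leq2\varepsilon A<\omega/2$. Thus $B_{1-\varepsilon}(o)\subset F$.

\textbf{Step 3: flux identities.} Define
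\begin{gather*}
\theta=\Phi/\rho,\qquad b=\langle\nabla\rho,\bn\rangle,\qquad J=\rho^{-m}jb,\qquad \mathcal{D}=(\dv_\Sigma X-m)+\rho(m-Hb)\geq0,\\
\chi=\mathbf{1}_{\Phi(F)}-\mathbf{1}_{\mathbb{B}_1},\qquad g(\theta)=\int_0^\infty\chi(r\theta)\,dr,\qquad R=\kappa+\int\varphi^2.
\end{gather*}
Let $\psi\in C^\infty(\Sp^m)$, extended to be homogeneous of degree zero, and put $\zeta=\psi\circ\Phi$. Since $\nabla\zeta\perp\nabla\rho$, formula \eqref{fv} with $Y=\zeta X$ near $\partial F$ becomes
\begin{equation}\label{A}
\int\big(m\varphi\zeta+\rho b\langle\nabla\zeta,\bn\rangle\big)=\int\mathcal{D}\zeta.
\end{equation}
Next apply \eqref{piola} and the divergence theorem on $F\setminus B_{1/2}(o)$ to the Euclidean fields $\psi\,k(r)r^{-m}\partial_r$, with $k$ Lipschitz, and $Z=r^{2-m}\nabla\psi$. This gives
\begin{align}
\int\zeta\,k(\rho)J&=\int_{\Sp^m}\psi(\theta)\Big(k(1)+\int_0^\infty k'(r)\chi(r\theta)\,dr\Big)d\theta,\label{B}\\
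\int\langle\widetilde Z,\bn\rangle&=\int_{\Sp^m}g\,\Delta_{\Sp^m}\psi.\label{Cc}
\end{align}

In particular $\int\mathcal{D}=m\int\varphi$ and $\int J=|\Sp^m|$. Hence
\[
\kappa=\int(1-\rho^{-m})+\int\rho^{-m}(1-jb)\geq\int\mathcal{D}-C\int\varphi^2+c\int(1-jb).
\]
As $1-jb\geq\max\{1-j,(1-b)/2\}$, we obtain
\begin{equation}\label{err}
\int\big(\mathcal{D}+(1-j)+(1-b)\big)\leq CR,\qquad\int|\varphi|\,|1-J|\leq CR.
\end{equation}

\textbf{Step 4: $\|g\|_{L^1(\Sp^m)}\leq CR$.} Both $s_i$ and $j/s_i$ lie in $[j,1]$. So $j(d\Phi)^{-1}-(d\Phi)^*$ has operator norm at most $1-j$, and
\[
|\widetilde Z-\rho^{2-m}\nabla\zeta|\leq C(1-j)\|\psi\|_{C^1}.
\]
Also $|\langle\nabla\zeta,\bn\rangle|\leq C\sqrt{1-b^2}\,\|\psi\|_{C^1}$. Therefore
\[
\big|\rho b\langle\nabla\zeta,\bn\rangle-\langle\widetilde Z,\bn\rangle\big|\leq C\big((1-j)+(1-b)+\varphi^2\big)\|\psi\|_{C^1}.
\]
By \eqref{B} with $k=r-1$, we have $\int\zeta\varphi J=\int_{\Sp^m}\psi g$. Together with \eqref{A}, \eqref{Cc} and \eqref{err}, this yields
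\begin{equation}\label{lin}
\Big|\int_{\Sp^m}g\,(\Delta_{\Sp^m}\psi+m\psi)\Big|\leq CR\|\psi\|_{C^1}.
\end{equation}

The choice of $o$ gives $\int\rho\,\theta=0$, and \eqref{B} gives $\int J\theta=0$. By \eqref{err}, $\rho-J$ differs from $(m+1)\varphi$ by $O(R)$ in $L^1(\Sigma)$. So $|\int\varphi\,\theta|\leq CR$, and hence $|\int_{\Sp^m}g\,\theta|\leq CR$.

The kernel of $\Delta_{\Sp^m}+m$ consists of the linear functions. By $W^{2,p}$ estimates on the round sphere, every smooth function bounded by $1$ can be written as $\xi\cdot\theta+\Delta_{\Sp^m}\psi+m\psi$ with $|\xi|+\|\psi\|_{C^1}\leq C$. The claim follows from \eqref{lin} by duality.

\textbf{Step 5: conclusion.} The signed Jacobian of $\theta:\Sigma\to\Sp^m$ is $J$. By the area formula and \eqref{B}, over almost every fibre of this map we have $\sum\operatorname{sign}J=1$ and $\sum\varphi\operatorname{sign}J=g$. So the number $\ell$ of points in the fibre is at least $1$, and
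\[
\int_{\Sp^m}(\ell-1)=\int(|J|-J)\leq C\int(1-b)\leq CR.
\]
Over a fibre, $\sum|\varphi|$ equals $|g|$ if $\ell=1$ and is at most $2\varepsilon(\ell-1)$ otherwise. Thus $\int|\varphi||J|\leq CR$, and \eqref{err} gives
\[
\int|\varphi|\leq CR\leq C\kappa+C\varepsilon\int|\varphi|.
\]
For small $\kappa$ the last term is absorbed. Finally, \eqref{B} with $\psi=1$ and $k=|r-1|$ gives
\[
|\mathbb{B}_1\setminus\Phi(F)|\leq\int_{\Sp^m}\int_0^\infty|\chi|\,dr\,d\theta=\int|\varphi|J\leq C\kappa.\qedhere
\]
\end{proof}

\subsection{Selection of a set with bounded mean curvature}

\begin{proof}[Proof of Theorem \ref{T3}]
By the coarea formula, there are radii $r_k\to\infty$ with $\limsup P(E\cap B_{r_k})\leq P(E)$. The quantity $\mathcal{A}$ is continuous under $L^1$ convergence, because
\begin{equation}\label{asym}
|E|\,\mathcal{A}(E)=\inf_o|\mathbb{B}_r\setminus\Phi_o(E)|
\end{equation}
and $\Phi_o$ does not increase volume. So it suffices to consider bounded sets.

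Let $\beta$ be the infimum of $P(E)/(N\omega^{1/N}|E|^{m/N})$ over bounded sets of positive volume. Small balls show that $\beta\leq1$. Given such an $E$, rescale so that $|E|=\omega$, and write $P(E)=\omega(\beta N+s^2)$ with $s\geq0$. Suppose that $s\leq1/2$. Among bounded sets $F$, minimize
\[
P(F)+\omega(\beta mx+2x^2),\qquad x=|F\triangle E|/\omega.
\]
Intersecting $F$ with a geodesic ball that contains $E$ increases neither term; for the perimeter, apply the divergence theorem to $\nabla\rho$ on the part removed. Hence a minimizer $F$ exists, and it is an almost minimizer.

By the definition of $\beta$ and \eqref{elem},
\[
P(F)\geq\beta N\omega(1-x)_+^{m/N}\geq\beta\omega(N-mx-x^2).
\]
Comparison with $E$ gives $x\leq s$ and $P(F)\leq P(E)$. In particular $|F|\geq\omega/2$.

Let $F_t$ be the image of $F$ under the flow of a smooth field $Y$. Then $|F_t\triangle F|\leq|t|\int_\Sigma|\langle Y,\bn\rangle|+o(t)$. By minimality,
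\[
\Big|\int_\Sigma\dv_\Sigma Y\Big|\leq(\beta m+4x)\int_\Sigma|\langle Y,\bn\rangle|.
\]
So $F$ has mean curvature $|H|\leq mh$, where $h=\beta+4s/m>0$. After all lengths are multiplied by $h$, Proposition \ref{KM} applies to $F$. Since $|\Sp^m|=N\omega$, it gives
\[
0\leq\kappa\leq h^m\omega(\beta N+s^2)-N\omega.
\]
Choosing sets $E$ with $s\to0$, we find that $\beta=1$.

Now take any $E$ with $s\leq1/2$. We have $1\leq h\leq1+Cs$ and $\kappa\leq Cs$. The second assertion of Proposition \ref{KM}, read in the metric in which $|E|=\omega$, gives a point $o$ with $|\mathbb{B}_{1/h}\setminus\Phi_o(F)|\leq Cs$. Therefore
\[
|\mathbb{B}_1\setminus\Phi_o(E)|\leq|\mathbb{B}_1\setminus\mathbb{B}_{1/h}|+|\mathbb{B}_{1/h}\setminus\Phi_o(F)|+|F\setminus E|\leq Cs.
\]
By \eqref{asym}, $\mathcal{A}(E)\leq Cs$. This also holds for $s>1/2$, since $\mathcal{A}\leq1$. As $P(E)=N\omega(1+s^2/N)$, the theorem follows.
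\end{proof}

\end{document}
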